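\documentclass{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}

\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Gsf}{\mathsf G}
\newcommand{\Hsf}{\mathsf H}
\newcommand{\Psf}{\mathsf P}
\newcommand{\Fc}{\mathcal F}
\newcommand{\Lc}{\mathcal L}
\newcommand{\Qc}{\mathcal Q}
\newcommand{\Pc}{\mathcal P}
\newcommand{\Ac}{\mathcal A}
\newcommand{\Nc}{\mathcal N}
\newcommand{\Rb}{\mathbb R}
\newcommand{\Eb}{\mathbb E}
\newcommand{\mfa}{\mathfrak a}
\newcommand{\norm}[1]{\|#1\|}

\begin{document}

\title{Error terms in orbital counting for relatively Anosov groups}
\author{Claude}
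\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the orbital counting and equidistribution theorems of Canary, Zhang, Zhu and Zimmer hold with a power-saving error term, for every relatively Anosov group and every linear functional with finite critical exponent. We also give a complete asymptotic expansion for the number of elements whose partial Cartan projection lies in a Euclidean ball. For relatively Borel Anosov groups, this counts orbit points in the symmetric space. Zariski density is not assumed.
\end{abstract}

\maketitle

\section{Introduction}

The Anosov groups of Labourie \cite{Lab} and the relatively Anosov groups of Kapovich--Leeb \cite{KL} and Zhu \cite{Zhu} extend convex cocompactness and geometric finiteness to Lie groups of higher rank. This paper concerns the growth of their orbits.

Let $\Gsf$ be a connected semisimple Lie group with finite center and no compact factors, and let $\theta$ be a non-empty symmetric set of simple restricted roots. The partial Cartan projection $\kappa_\theta\colon\Gsf\to\mfa_\theta$ records the displacement of a basepoint as a vector, and a functional $\phi\in\mfa_\theta^*$ turns this vector into a number. Let $\Gamma\subset\Gsf$ be relatively $\Psf_\theta$-Anosov (such groups are always taken to be non-elementary). Canary, Zhang, Zhu and Zimmer \cite[Thm.\ 1.1]{CZZZ} proved that if the critical exponent $\delta=\delta^\phi_\Gamma$ is finite, then the number of $\gamma\in\Gamma$ with $\phi(\kappa_\theta(\gamma))\le R$ is asymptotic to $Ce^{\delta R}$. We obtain an exponentially small relative error under the same hypotheses.

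\begin{theorem}\label{thm:count}
Let $\Gamma\subset\Gsf$ be relatively $\Psf_\theta$-Anosov and let $\phi\in\mfa_\theta^*$ satisfy $\delta:=\delta_\Gamma^\phi<\infty$. There are $C_\phi,\epsilon>0$ such that, as $R\to\infty$,
\[
\#\{\gamma\in\Gamma:\phi(\kappa_\theta(\gamma))\le R\}=C_\phi e^{\delta R}+O\big(e^{(\delta-\epsilon)R}\big).
\]
\end{theorem}

The equidistribution theorem \cite[Thm.\ 1.2]{CZZZ} improves in the same way. Write $U_\theta(\gamma)$ for the Cartan attractor of $\gamma$ in the flag manifold $\Fc_\theta$. Define $\bar\phi$ by $\bar\phi(\kappa_\theta(g))=\phi(\kappa_\theta(g^{-1}))$, and let $\mu$ and $\bar\mu$ be the Patterson--Sullivan measures of dimension $\delta$ for $\phi$ and $\bar\phi$.

\begin{theorem}\label{thm:equi}
In the setting of Theorem \ref{thm:count}, there are $C_\phi,\epsilon>0$ such that every Lipschitz function $f\colon\Fc_\theta^2\to\Rb$ satisfies
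\[
\sum_{\substack{\gamma\in\Gamma\\ \phi(\kappa_\theta(\gamma))\le R}}f\big(U_\theta(\gamma^{-1}),U_\theta(\gamma)\big)=C_\phi e^{\delta R}\int f\,d(\bar\mu\otimes\mu)+O\big(\norm f_{\Lip}\,e^{(\delta-\epsilon)R}\big).
\]
\end{theorem}

Theorem \ref{thm:count} is the case of a constant function. Our estimates are uniform enough in $\phi$ to allow the functional to be replaced by a norm.

\begin{theorem}\label{thm:ball}
Let $\Gamma\subset\Gsf$ be relatively $\Psf_\theta$-Anosov and let $\norm\cdot$ be any Euclidean norm on $\mfa_\theta$. There are $\delta,c_0>0$ and $c_1,c_2,\ldots\in\Rb$ such that for every $n\ge0$,
\[
\#\{\gamma\in\Gamma:\norm{\kappa_\theta(\gamma)}\le R\}=e^{\delta R}\Big(c_0+\frac{c_1}R+\dots+\frac{c_n}{R^n}+O_n(R^{-n-1})\Big).
\]
In particular, if $\Gamma$ is relatively Borel Anosov and $x$ is a point of the Riemannian symmetric space of $\Gsf$, then $\#\{\gamma\in\Gamma:\mathrm{dist}(x,\gamma x)\le R\}$ has such an expansion.
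\end{theorem}

The main tool is an exact renewal equation for the function $e^{-\delta\phi(\kappa_\theta(\gamma))}$ on $\Gamma$ (Proposition \ref{prop:renewal}). It turns the counting problem into one about a contracting random walk with an exponential moment, without using a Markov partition or a flow. We then prove a Dolgopyat-type estimate for this walk (Proposition \ref{prop:dolgopyat}). The exponent $\epsilon$ is not explicit. We also do not obtain error terms for the general transverse groups with finite BMS measure treated in \cite[Sec.\ 3]{CZZZ}.

\medskip\noindent
{\bf Historical remarks:}
In rank one, the leading term in Theorem \ref{thm:equi} is contained in Roblin's work \cite{Rob}. Exponential mixing in the presence of cusps was proved there by Li--Pan \cite{LP} and Khalil \cite{Kha}. For Anosov groups, the leading term in Theorem \ref{thm:count} is due to Sambarino \cite{Sam1}. Power savings in the count of conjugacy classes were found by Delarue--Monclair--Sanders \cite{DMS} for irreducible projective Anosov groups and by Chow--Sarkar \cite{CS} for Zariski dense Anosov groups. We know of no earlier power saving for general relatively Anosov groups.

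For Zariski dense Anosov groups, the leading term in Theorem \ref{thm:ball} is due to Sambarino \cite{Sam2} and Edwards--Lee--Oh \cite{ELO1,ELO2}. The closest work with cusps is that of Kim--Oh--Pan \cite{KOP}. Using a countable Markov coding, they prove local mixing and obtain the leading term for Zariski dense relatively Borel Anosov representations of Fuchsian groups whose peripheral subgroups satisfy a root-balance condition. For three classes of these representations, Edwards--Lee--Oh \cite{ELO2} deduce a relative error $O(R^{-\eta})$ for some $\eta>0$. Theorem \ref{thm:ball} removes the restrictions on the group, its cusps and its Zariski closure, and gives every order of the expansion.

Several ideas in the proof are borrowed. Counting by renewal theory goes back to Lalley \cite{Lal}, and covering a limit set by expanded neighborhoods to Sullivan \cite{Sul}. Patterson--Sullivan measures were realized as stationary measures by Connell--Muchnik \cite{CM}, and with an exponential moment, for convex cocompact groups, by Li in the appendix to \cite{LNP}. The weighted norm in Lemma \ref{lem:step} follows Hairer--Mattingly \cite{HM}. The cancellation mechanism is Dolgopyat's \cite{Dol}. We use it with cylinders adapted to the frequency, as Stoyanov \cite{Sto} does, and with local norms like those of Dyatlov--Jin \cite{DJ}. For Zariski dense walks on split groups, an estimate like Proposition \ref{prop:dolgopyat} was proved by Li \cite{Li} using sum-product theory.

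\section{Background}

We write $u\lesssim v$ if $u\le Cv$ for a constant $C$, and $u\asymp v$ if $u\lesssim v\lesssim u$. The constants $c,C>0$ may change from line to line. We set $\norm f_{\Lip}=\norm f_\infty+\Lip(f)$.

\subsection{Cartan projections and Tits representations}
Our notation follows \cite[Sec.\ 2]{CZZZ}. Fix a decomposition $\Gsf=\mathsf K\exp(\mfa^+)\mathsf K$, with Cartan projection $\kappa$, simple restricted roots $\Delta$ and fundamental weights $\omega_\alpha$. The set $\theta\subset\Delta$ is invariant under the opposition involution $\iota$. The weights $\omega_\alpha$, $\alpha\in\theta$, are coordinates on $\mfa_\theta=\bigcap_{\alpha\in\Delta\smallsetminus\theta}\ker\alpha$, and $\kappa_\theta(g)$ has coordinates $\omega_\alpha(\kappa(g))$. If $g=ke^{\kappa(g)}k'$, then $U_\theta(g)=k\Psf_\theta\in\Fc_\theta=\Gsf/\Psf_\theta$. Let $B_\theta\colon\Gsf\times\Fc_\theta\to\mfa_\theta$ be the partial Iwasawa cocycle. Using the Killing norm, put
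\[
|g|=\norm{\kappa(g)},\qquad a(g)=\min_{\alpha\in\theta}\alpha(\kappa(g)).
\]
Both are invariant under inversion, and $|gh|\le|g|+|h|$.

Let $\Phi$ be an irreducible proximal representation with highest restricted weight $\varpi$. Choose an inner product for which the Cartan involution becomes inverse transpose, and a unit highest weight vector $v^+$. Then
\begin{equation}\label{eq:goodnorm}
\log\norm{\Phi(g)}=\varpi(\kappa(g)),\qquad \log\norm{\Phi(gk)v^+}=\varpi(B_\Delta(g,k\Psf_\Delta))
\end{equation}
for $k\in\mathsf K$. Each $\alpha\in\Delta$ has a \emph{Tits representation} $\Phi_\alpha\colon\Gsf\to\mathsf{SL}(V_\alpha)$ of this kind. Its highest weight is $N_\alpha\omega_\alpha$ with $N_\alpha>0$, and we may take it to come from an algebraic representation of the adjoint group. For $\alpha\in\theta$ there are smooth equivariant maps $x\mapsto\Rb v_\alpha(x)$ and $x\mapsto\Rb l_\alpha(x)$ from $\Fc_\theta$ to $\mathbb P(V_\alpha)$ and $\mathbb P(V_\alpha^*)$, where $v_\alpha(x)$ and $l_\alpha(x)$ have norm one, such that:
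\begin{itemize}
\item[(T1)] $\norm{\wedge^2\Phi_\alpha(g)}=e^{-\alpha(\kappa(g))}\norm{\Phi_\alpha(g)}^2$.
\item[(T2)] The map $x\mapsto(\Rb v_\alpha(x))_{\alpha\in\theta}$ is an embedding, and $l_\alpha(x)(v_\alpha(y))\neq0$ when $x$ and $y$ are transverse.
\item[(T3)] If $a(g)>0$, then $\Phi_\alpha(g)/\norm{\Phi_\alpha(g)}$ is within $e^{-a(g)}$ of one of the operators $\pm v_\alpha(U_\theta(g))\otimes l_\alpha(U_\theta(g^{-1}))$.
\end{itemize}
See \cite[Ch.\ 6]{BQ} and \cite[Sec.\ 3]{GGKW}. These facts remain true for groups with compact factors.

\subsection{Relatively Anosov groups and Patterson--Sullivan measures}
A subgroup $\Gamma\subset\Gsf$ is \emph{$\Psf_\theta$-transverse} if $a(\gamma)\to\infty$ as $\gamma$ leaves finite sets, and the set $\Lambda$ of limits of $U_\theta(\gamma)$ consists of pairwise transverse flags. It then acts on $\Lambda$ as a convergence group. It is \emph{relatively $\Psf_\theta$-Anosov} if each $x\in\Lambda$ is of one of the following types:
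\begin{itemize}
\item \emph{conical}: there are $\gamma_n\in\Gamma$ and $b\ne b'$ with $\gamma_nx\to b$ and $\gamma_ny\to b'$ for all $y\in\Lambda\smallsetminus\{x\}$;
\item \emph{(bounded) parabolic}: the stabilizer of $x$ acts properly and cocompactly on $\Lambda\smallsetminus\{x\}$.
\end{itemize}
As in \cite{CZZ2}, $\Lambda$ is assumed infinite, and $\Gamma$ and its parabolic stabilizers are finitely generated. So $\Lambda$ is perfect, and every finite index subgroup acts minimally on it. We fix such a group $\Gamma$.

Dividing $\Gsf$ by the simple factors contained in $\Psf_\theta$ changes neither $\kappa_\theta$ nor $\Fc_\theta$, and the quotient map has finite kernel on $\Gamma$. We may therefore assume that $\Psf_\theta$ contains no simple factor.

The \emph{critical exponent} $\delta^\phi_\Gamma$ is the infimum of the $s>0$ with $\sum_{\gamma\in\Gamma} e^{-s\phi(\kappa_\theta(\gamma))}<\infty$. We use the following known results.

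\begin{theorem}\label{thm:known}\leavevmode
\begin{enumerate}
\item \cite[Thm.\ 10.1]{CZZ2} The following are equivalent: $\delta^\phi_\Gamma<\infty$; $\phi(\kappa_\theta(\gamma))\to+\infty$ as $\gamma$ leaves finite sets; $\phi(\kappa_\theta(\gamma))\ge c|\gamma|-C$ on $\Gamma$ for some $c,C>0$.
\item {\rm(\cite[Thm.\ 1.7 and Sec.\ 13]{ZZ}, together with (1))} There are $c,C>0$ with $a(\gamma)\ge c|\gamma|-C$ on $\Gamma$.
\item \cite[Cor.\ 7.2]{CZZ2} If $\delta^\phi_\Gamma<\infty$, then $\delta^\phi_P<\delta_\Gamma^\phi$ for each parabolic stabilizer $P$.
\item \cite[Thm.\ 1.4]{CZZ1}, \cite[Thm.\ 1.1]{CZZ2} If $\delta=\delta^\phi_\Gamma<\infty$, there is a unique probability measure $\mu$ on $\Lambda$ with $d\gamma_*\mu/d\mu=e^{-\delta\phi(B_\theta(\gamma^{-1},\cdot))}$ for all $\gamma\in\Gamma$. This \emph{Patterson--Sullivan measure} gives full mass to the conical points.
\item \cite{Tuk,Yam,Bow} There are finitely many orbits of parabolic points, and no parabolic point is conical. The group $\Gamma$ acts properly by isometries on a proper geodesic Gromov hyperbolic space whose boundary is equivariantly homeomorphic to $\Lambda$. This action is cocompact outside an invariant family of disjoint open horoballs centered at the parabolic points.
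\end{enumerate}
\end{theorem}

By minimality, $\mu$ has full support in $\Lambda$. Also $\delta>0$, since a non-elementary convergence action has no invariant probability measure.

\subsection{A compactification}
We use a Satake-type compactification to treat group elements and flags together. Let $M_\alpha$ be the set of rays of non-zero positive semidefinite operators $Q$ on $V_\alpha$. Its metric is the sine of the Hilbert--Schmidt angle, and $g$ acts by $Q\mapsto\Phi_\alpha(g)Q\Phi_\alpha(g)^t$. Give $M=\prod_{\alpha\in\theta}M_\alpha$ the maximum metric $d$, and let $o\in M$ be the tuple of identity operators. The orthogonal projections onto the lines $\Rb v_\alpha(x)$ give a bi-Lipschitz embedding $\Fc_\theta\subset M$. The formula
\[
2N_\alpha\,\omega_\alpha\big(B(g,x)\big)=\log\frac{\norm{\Phi_\alpha(g)Q_\alpha\Phi_\alpha(g)^t}}{\norm{Q_\alpha}},\qquad x=(Q_\alpha)_{\alpha\in\theta},
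\]
with operator norms, defines a cocycle $B\colon\Gsf\times M\to\mfa_\theta$. It extends $B_\theta$ and satisfies $B(g,o)=\kappa_\theta(g)$. Moreover $\norm{B(g,x)}\lesssim|g|$, the map $g$ is $e^{C|g|}$-Lipschitz, and
\begin{equation}\label{eq:U}
d(go,U_\theta(g))\lesssim e^{-a(g)}.
\end{equation}
So $X:=\Gamma o\sqcup\Lambda$ is compact, $\Gamma o$ is dense in $X$, and every neighborhood of $\Lambda$ in $X$ has finite complement.

Say that $g$ is \emph{$D$-tight at $x$} if $\norm{\kappa_\theta(g)-B(g,x)}\le D$. Every $g$ is $0$-tight at $o$.

\begin{lemma}\label{lem:tight}\leavevmode
\begin{enumerate}
\item On the set where $g$ is $D$-tight, $g$ is $C_De^{-a(g)}$-Lipschitz and $B(g,\cdot)$ is $C_D$-Lipschitz, with $C_D$ depending only on $D$.
\item If $g$ is $D$-tight at $ho$, then $d((gh)^{-1}o,h^{-1}o)\le C_De^{-a(h)}$.
\item For each $r>0$ there is $D$ such that every $\gamma\in\Gamma$ is $D$-tight at every $x\in X$ with $d(x,\gamma^{-1}o)\ge r$.
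\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $TQ=\Phi_\alpha(g)Q\Phi_\alpha(g)^t/\norm{\Phi_\alpha(g)}^2$. For the Hilbert--Schmidt norm, $\norm T=1$ and $\norm{\wedge^2T}\le e^{-a(g)}$. At tight points, unit representatives satisfy $\norm{TQ}\ge c_D$. Hence
\[
\frac{\norm{TQ\wedge TQ'}}{\norm{TQ}\norm{TQ'}}\le c_D^{-2}e^{-a(g)}\norm{Q\wedge Q'}.
\]
The operator norm of $TQ$ is $1$-Lipschitz in $Q$ and bounded below at tight points, which gives the claim about $B$.

(2) The hypothesis says that $\norm{\kappa_\theta(g)+\kappa_\theta(h)-\kappa_\theta(gh)}\le D$. Applying $\iota$ shows that $h^{-1}$ is $D$-tight at $g^{-1}o$. Now use (1).

(3) Otherwise there are distinct $\gamma_n$ and points $x_n\to x\in X$ such that $\gamma_n^{-1}o\to y\in\Lambda\smallsetminus\{x\}$ and $\norm{\kappa_\theta(\gamma_n)-B(\gamma_n,x_n)}\to\infty$. Represent $x$ by operators $Q_\alpha$ of norm one. By (T3),
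\[
\exp\big(2N_\alpha\omega_\alpha(B(\gamma_n,x_n)-\kappa_\theta(\gamma_n))\big)\to l_\alpha(y)Q_\alpha l_\alpha(y)^t.
\]
This limit is positive for every $\alpha$, because either $Q_\alpha$ is definite or $x$ is a flag transverse to $y$. This is a contradiction.
\end{proof}

In particular, if $(\gamma_n^{-1}o,\gamma_no)\to(x,y)\in\Lambda^2$, then $\gamma_n\to y$ locally uniformly on $X\smallsetminus\{x\}$. For a finite index subgroup $\Gamma'$, the set of such limits with $\gamma_n\in\Gamma'$ is therefore non-empty, closed and $(\Gamma'\times\Gamma')$-invariant. By minimality,
\begin{equation}\label{eq:pairs}
\text{every point of $\Lambda^2$ is a limit of pairs $(\gamma^{-1}o,\gamma o)$ with $\gamma\in\Gamma'$.}
\end{equation}

\section{The proof of Theorem \ref{thm:equi}}\label{sec:main}

Fix $\phi$ with $\delta=\delta^\phi_\Gamma<\infty$, and set $m(\gamma)=e^{-\delta\phi(\kappa_\theta(\gamma))}$. By Theorem \ref{thm:known}, $m$ is bounded, and there is $\eta_0>0$ such that
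\begin{equation}\label{eq:sums}
\sum_{\gamma\in\Gamma}m(\gamma)e^{-a(\gamma)+\eta_0|\gamma|}<\infty\qquad\text{and}\qquad\sum_{\gamma\in gP}m(\gamma)e^{\eta_0|\gamma|}<\infty
\end{equation}
for every coset $gP$ of a parabolic stabilizer.

There are four steps. We first express $B$ in terms of a group in which a finite index subgroup of $\Gamma$ is Zariski dense (Proposition \ref{prop:model}). Next we construct the renewal equation (Proposition \ref{prop:renewal}), and then bound its transfer operators at high frequency (Proposition \ref{prop:dolgopyat}). Last, we continue the Poincar\'e series past its critical line (Proposition \ref{prop:series}). The theorem is deduced in Section \ref{sec:finish}.

\subsection{Passing to a Zariski closure}

\begin{proposition}\label{prop:model}
There are a finite index subgroup $\Gamma_0\subset\Gamma$, a connected semisimple linear group $\Hsf$, a homomorphism $\Gamma_0\to\Hsf$ with Zariski dense image, a set $\theta'$ of simple restricted roots of $\Hsf$, and an equivariant Lipschitz map $\pi\colon\Lambda\to\Hsf/\Psf_{\theta'}$ with the following properties. For $\beta\in\theta'$, let $\Psi_\beta\colon\Hsf\to\mathsf{SL}(V'_\beta)$ be the Tits representation, and let $e_\beta(y)$ be a unit vector in the line determined by $\pi(y)$. Then for $g\in\Gamma_0$ and $y\in\Lambda$:
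\begin{enumerate}
\item $\log\norm{\Psi_\beta(g)}\lesssim1+|g|$ and $q_\beta(g):=\norm{\wedge^2\Psi_\beta(g)}/\norm{\Psi_\beta(g)}^2\lesssim e^{-a(g)}$.
\item If $g$ is $D$-tight at $y$, then $\norm{\Psi_\beta(g)e_\beta(y)}\ge c_D\norm{\Psi_\beta(g)}$.
\item There are numbers $\xi_\beta$, a homomorphism $\mathsf c_\xi\colon\Gamma_0\to\Rb$ and a Lipschitz function $u_\xi$ on $\Lambda$, all linear in $\xi\in\mfa_\theta^*$, such that
\begin{gather*}
\xi(B(g,y))=\tau_\xi(g,y)+u_\xi(gy)-u_\xi(y),\quad\text{where}\\
\tau_\xi(g,y):=\mathsf c_\xi(g)+\sum_{\beta\in\theta'}\xi_\beta\log\norm{\Psi_\beta(g)e_\beta(y)}.
\end{gather*}
\item The seminorm $[\xi]:=\max_\beta|\xi_\beta|$ satisfies $[\phi]>0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\bar V_\alpha$ be the quotient of the span of $v_\alpha(\Lambda)$ by its intersection with $\bigcap_{x\in\Lambda}\ker l_\alpha(x)$. Let $\bar\Phi_\alpha$ be the induced representation of $\Gamma$. By (T2), the image $\bar v_\alpha(y)$ of $v_\alpha(y)$ is non-zero, so it has norm $\asymp1$. By Lemma \ref{lem:tight}(3), each $\gamma$ is uniformly tight at some point of $\Lambda$. Hence
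\begin{equation}\label{eq:bar}
\norm{\bar\Phi_\alpha(\gamma)}\asymp\norm{\Phi_\alpha(\gamma)}\quad\text{and}\quad\norm{\wedge^2\bar\Phi_\alpha(\gamma)}\lesssim e^{-a(\gamma)}\norm{\bar\Phi_\alpha(\gamma)}^2.
\end{equation}
Let $\Gamma'$ have finite index. By \eqref{eq:pairs} and (T3), the closure of $\Rb\cdot\bar\Phi_\alpha(\Gamma')$ contains $\bar v_\alpha(y)\otimes l_\alpha(x)$ for all $x,y\in\Lambda$. The $l_\alpha(x)$ have no common kernel in $\bar V_\alpha$, and the $\bar v_\alpha(y)$ span it. So $\Gamma'$ acts irreducibly. Taking $x\neq y$ shows that it contains proximal elements.

Rescale $\bar\Phi_\alpha$ by a positive character to get a representation $\hat\Phi_\alpha$ of determinant $\pm1$. Let $\Hsf$ be the identity component, as a Lie group, of the Zariski closure of the image of $\bigoplus_\alpha\hat\Phi_\alpha$. Let $\Gamma_0$ be its preimage. Since $\Hsf$ is irreducible on each $\bar V_\alpha$, it is reductive. A central element preserves the attracting line of a proximal element, so it acts on $\bar V_\alpha$ by a real scalar, which must be $\pm1$. Thus $\Hsf$ is semisimple.

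Write the highest weight of $\bar V_\alpha$ as $\sum_\beta n_{\alpha\beta}\varpi_\beta$. Here $\varpi_\beta$ is the highest weight of $\Psi_\beta$ and $n_{\alpha\beta}\ge0$. Let $\theta'$ consist of those $\beta$ for which some $n_{\alpha\beta}$ is positive, and give $\bar V_\alpha$ an inner product as in \eqref{eq:goodnorm}. The orbit of the tuple of highest weight lines in $\prod_\alpha\mathbb P(\bar V_\alpha)$ is a compact submanifold, identified with $\Hsf/\Psf_{\theta'}$. It contains a tuple of top singular directions of each element of $\Hsf$. Taking limits, it contains $\pi(y):=(\Rb\bar v_\alpha(y))_\alpha$. The map $\pi$ is equivariant and Lipschitz, and \eqref{eq:goodnorm} gives
\begin{align*}
\log\norm{\hat\Phi_\alpha(g)}&=\sum_\beta n_{\alpha\beta}\log\norm{\Psi_\beta(g)},\\
\log\frac{\norm{\hat\Phi_\alpha(g)\bar v_\alpha(y)}}{\norm{\bar v_\alpha(y)}}&=\sum_\beta n_{\alpha\beta}\log\norm{\Psi_\beta(g)e_\beta(y)}.
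\end{align*}
The first identity gives the first half of (1). If $n_{\alpha\beta}>0$, then the highest weight of $\bar V_\alpha$ minus $\beta$ is again a weight, so \eqref{eq:bar} and (T1) give the second half. If $g$ is $D$-tight at $y$, the two left sides differ by a bounded amount. The right sides differ by a sum of non-negative terms, and (2) follows. The second identity and
\[
\bar\Phi_\alpha(g)\bar v_\alpha(y)=\pm e^{N_\alpha\omega_\alpha(B(g,y))}\bar v_\alpha(gy)
\]
give (3) for $\xi=N_\alpha\omega_\alpha$, with $u_\xi=-\log\norm{\bar v_\alpha}$. We extend it by linearity.

Finally, if all $\phi_\beta$ vanished, then (3) at a tight point would give $\phi(\kappa_\theta(g))=\mathsf c_\phi(g)+O(1)$ on $\Gamma_0$. Then $\phi(\kappa_\theta(g))+\phi(\kappa_\theta(g^{-1}))$ would be bounded, contrary to Theorem \ref{thm:known}(1).
\end{proof}

If $x\in\Lambda$ and an open set $O\subset X$ meets $\Lambda$, then
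\begin{equation}\label{eq:dense}
\{\gamma\in\Gamma_0:\gamma x\in O\}\text{ has Zariski dense image in }\Hsf.
\end{equation}
Indeed, by minimality finitely many left translates of this set cover $\Gamma_0$, and $\Hsf$ is Zariski irreducible.

\subsection{The renewal step}
Fix distinct points $x_0,y_0\in\Lambda$ and put $r_0=d(x_0,y_0)/3$. Let $O^-$ and $O^+$ be the open balls in $X$ of radius $r_0/2$ about $x_0$ and $y_0$. Let $f_0\colon X\to\Rb$ be the multiple of $\max\{0,r_0-d(\cdot,y_0)\}$ with $\mu(f_0)=1$. Set
\[
Y=\supp f_0,\qquad\mu_0=f_0\mu,\qquad m_0(\gamma)=f_0(\gamma o)m(\gamma).
\]
We view functions on $\Gamma$ as measures. We say that $\nu$ has an \emph{exponential moment} if $\sum_\gamma|\nu(\gamma)|e^{\eta|\gamma|}<\infty$ for some $\eta>0$.

\begin{proposition}\label{prop:renewal}
There are non-negative measures $\nu,\nu',\rho,\rho'$ on $\Gamma$ with exponential moments, where $\nu$ is a probability measure with support $S\subset\Gamma_0$, such that:
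\begin{enumerate}
\item $m_0=\nu*m_0+\rho$ and $m=\nu'*m_0+\rho'$. Also $\mu_0=\nu*\mu_0$ and $\mu=\nu'*\mu_0$.
\item Each $g\in S$ maps $Y$ into $Y$ and is $\frac12$-Lipschitz on $Y$.
\item For some $D$, all elements of $\supp\nu'$ and of the monoid $S^*$ generated by $S$ are $D$-tight on $Y$.
\item $S$ contains all but finitely many $g\in\Gamma_0$ with $(g^{-1}o,go)\in O^-\times O^+$.
\end{enumerate}
\end{proposition}

We begin with a partition of unity, which takes the place of a coding.

\begin{lemma}\label{lem:partition}
There is $r>0$ such that the following holds, with $X_g=\{x\in X:d(x,g^{-1}o)\ge r\}$. For every finite $F\subset\Gamma$ there are a set $\Ac\subset\Gamma_0\smallsetminus F$ and functions $\chi_g\colon X\to[0,1]$, $g\in\Ac$, such that:
\begin{enumerate}
\item up to a finite set, $\Ac$ lies in finitely many cosets of parabolic stabilizers;
\item $\chi_g$ vanishes outside $X_g$, and $\sup_g\Lip(\chi_g)<\infty$;
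\item $\sum_g\chi_g(g^{-1}x)\le1$, with equality except at finitely many points, each of which is parabolic or in $\Gamma o$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Conical points.} Let $x$ be conical, and take a ray from a basepoint $*$ to $x$ in the space of Theorem \ref{thm:known}(5). The ray does not eventually stay in the horoballs. So it passes within a uniform distance $R_0$ of points $g_n*$, with $g_n\in\Gamma_0$ distinct. Its translates by $g_n^{-1}$ subconverge to a geodesic line which passes within $R_0$ of $*$. The endpoints of this line are $\lim g_n^{-1}x$ and the limit of $g_n^{-1}$ on $\Lambda\smallsetminus\{x\}$, which is $\lim g_n^{-1}o$. The endpoint pairs of such lines form a compact set off the diagonal. Thus, for all small $r$, independently of $x$, there is $g\in\Gamma_0\smallsetminus F$ with $d(g^{-1}x,g^{-1}o)>r$. For this one $g$, choose a Lipschitz function $\chi^x_g\colon X\to[0,1]$ which vanishes outside $X_g$ and equals $1$ near $g^{-1}x$.

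\emph{Parabolic points.} Let $p$ be one of finitely many representatives of the $\Gamma_0$-orbits of parabolic points, with stabilizer $P\subset\Gamma_0$. Properness on $\Lambda\smallsetminus\{p\}$ forces $ho\to p$ as $h\to\infty$ in $P$. So $P$ acts properly on $X\smallsetminus\{p\}$.

We claim that this action is cocompact. Let $K\subset\Lambda\smallsetminus\{p\}$ be compact with $PK=\Lambda\smallsetminus\{p\}$. For $\gamma\in\Gamma$, choose $z_\gamma\in\Lambda$ with $d(z_\gamma,\gamma^{-1}p)\ge\frac12\diam\Lambda$, and then $\gamma'\in P\gamma$ with $\gamma'z_\gamma\in K$. Suppose that $\gamma_n'o\to p$, and pass to a subsequence with $(\gamma_n')^{-1}o\to q$. Then $(\gamma'_n)^{-1}\to q$ locally uniformly off $p$, so $z_{\gamma_n}\to q$. But $(\gamma_n')^{-1}p=\gamma_n^{-1}p$ stays away from $z_{\gamma_n}$. This makes $p$ conical, which is impossible. So the points $\gamma'o$ stay away from $p$, proving the claim.

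By normalizing a bump function, we now get a Lipschitz function $\chi^p\ge0$, compactly supported in $X\smallsetminus\{p\}$, with $\sum_{h\in P}\chi^p(h^{-1}y)=1$ for $y\ne p$. We require $2r\le d(p,\supp\chi^p)$ for each representative $p$. Let $x=\gamma p$ with $\gamma\in\Gamma_0$. All but finitely many $g\in\gamma P$ satisfy $g\notin F$ and $d(g^{-1}o,p)\le r$. For these $g$, put $\chi_g^x=\chi^p$.

\emph{Gluing.} Set all remaining $\chi_g^x$ equal to zero. For each $x\in\Lambda$, the sum $\sum_g\chi_g^x(g^{-1}y)$ is at most $1$. It equals $1$ on a neighborhood $O_x$ of $x$, except at $x$ itself when $x$ is parabolic. Cover $\Lambda$ by finitely many $O_{x_i}$. Choose Lipschitz functions $\psi_i\ge0$, supported in $O_{x_i}$, whose sum is at most $1$ and equals $1$ near $\Lambda$. Let $\chi_g=\sum_i\chi_g^{x_i}\cdot(\psi_i\circ g)$ and $\Ac=\{g:\chi_g\ne0\}$. Then (1) and (3) hold. If $\chi\colon X\to[0,1]$ vanishes outside $X_g$, then for any function $u$,
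\begin{equation}\label{eq:product}
\Lip(\chi u)\le\Lip(u|_{X_g})+\Lip(\chi)\sup_{X_g}|u|.
\end{equation}
By Lemma \ref{lem:tight}, the maps $g|_{X_g}$ are uniformly Lipschitz, so (2) follows.
\end{proof}

Let $\Gamma$ act on functions on $X$ by $(g\cdot f)(x)=e^{-\delta\phi(B(g^{-1},x))}f(g^{-1}x)$, and put $m_f(\gamma)=f(\gamma o)m(\gamma)$. Then
\begin{equation}\label{eq:action}
(g\cdot f)\mu=g_*(f\mu)\qquad\text{and}\qquad m_{g\cdot f}(\gamma)=m_f(g^{-1}\gamma).
\end{equation}

\begin{lemma}\label{lem:step}
There are $K\ge2$, $\eta,\epsilon>0$, a set $\Ac\subset\Gamma_0$, and finite sets $F'\subset\Gamma_0$ and $E\subset\Gamma o$ with the following properties. Each $g\in\Ac$ is $\frac12$-Lipschitz on $X_g$, and each $h\in F'$ is $\frac12$-Lipschitz on $Y$. Away from the parabolic points, every Lipschitz function $f\ge0$ on $X$ can be written as
\[
f=t\,(h\cdot f_0)+b+\sum_{g\in\Ac}g\cdot f_g,
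\]
where $h\in F'$, $0\le t\le\mu(f)$, $0\le b\le f1_E$, and $f_g\ge0$ is Lipschitz and supported in $X_g$. With $\Nc(f):=\Lip(f)+K\mu(f)$, we have
\[
\sum_{g\in\Ac}e^{\eta|g|}\Nc(f_g)\le(1-\epsilon)\Nc(f).
\]
\end{lemma}

\begin{proof}
We first decompose $f$ with $t=0$. Take $\Ac$ and $\chi_g$ from Lemma \ref{lem:partition}. For a small $r_1>0$, put
\[
\tilde f=\min\big\{f,\ \max\nolimits_\Lambda f+r_1\Lip(f)\big\},\qquad f_g(x)=\chi_g(x)e^{-\delta\phi(B(g,x))}\tilde f(gx).
\]
Then $g\cdot f_g=(\chi_g\circ g^{-1})\tilde f$, and $\tilde f=f$ within distance $r_1$ of $\Lambda$. So, away from the parabolic points, $b=f-\sum g\cdot f_g$ lies between $0$ and $f1_E$ for a finite set $E$ independent of $f$. In particular $\sum_g\mu(f_g)=\mu(f)$.

Lemma \ref{lem:tight} and \eqref{eq:product} give
\[
\norm{f_g}_{\Lip}\le m(g)\big(Ce^{-a(g)}\Lip(f)+C_F\norm{\tilde f}_\infty\big),
\]
where $C$ does not depend on the finite set $F$. By \eqref{eq:sums}, we can choose $F$ so that $C\sum_{g\notin F}m(g)e^{-a(g)}\le\frac18$ and each $g\notin F$ is $\frac12$-Lipschitz on $X_g$. Then $\sum_{g\in\Ac}m(g)e^{\eta_0|g|}<\infty$, again by \eqref{eq:sums}. Balls of radius $r_1$ centered in $\Lambda$ have $\mu$-measure bounded below, so
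\[
\norm{\tilde f}_\infty\le2r_1\Lip(f)+C_{r_1}\mu(f).
\]
Taking $r_1$ small, we find $K_0$ with
\begin{equation}\label{eq:LY0}
\sum_g\Lip(f_g)\le\tfrac14\Lip(f)+K_0\mu(f),\qquad\sum_ge^{\eta_0|g|}\norm{f_g}_{\Lip}\lesssim\norm f_{\Lip}.
\end{equation}

Let $L=4(K_0+1)$. By \eqref{eq:pairs}, Lemma \ref{lem:tight} and compactness, there is a finite set $F'\subset\Gamma_0$ of $\frac12$-Lipschitz maps on $Y$ such that every ball of radius $1/(2L)$ centered in $\Lambda$ contains $hY$ for some $h\in F'$. Choose $t_0\in(0,1)$ with $t_0\norm{h\cdot f_0}_{\Lip}\le\frac12$ for all $h\in F'$. Put $K=(K_0+2)/t_0$.

If $\Lip(f)>L\mu(f)$, we use the decomposition above. Otherwise $f\ge\mu(f)/2$ on one of these balls. Then $f-t_0\mu(f)\,h\cdot f_0\ge0$ for some $h\in F'$, and we decompose this function instead. Its integral is $(1-t_0)\mu(f)$ and its Lipschitz constant is at most $\Lip(f)+\mu(f)$. In both cases \eqref{eq:LY0} yields
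\[
\sum_g\Nc(f_g)\le\tfrac12\Lip(f)+(K-1)\mu(f)\le(1-K^{-1})\Nc(f).
\]
Since $\norm f_\infty\le\Nc(f)$, it also yields $\sum_ge^{\eta_0|g|}\Nc(f_g)\lesssim\Nc(f)$. Interpolating by H\"older's inequality proves the lemma for small $\eta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:renewal}]
Apply Lemma \ref{lem:step} to $f$, then to each $f_g$, and so on. For each word $w=(g_1,\dots,g_n)\in\Ac^n$, which we let act as its product, we obtain a function $f_w$ and its data $t_w,h_w,b_w$. Away from the parabolic points,
\[
f=\sum_{k<n}\sum_{w\in\Ac^k}\big(t_w\,(wh_w\cdot f_0)+w\cdot b_w\big)+\sum_{w\in\Ac^n}w\cdot f_w,
\]
and $\sum_{w\in\Ac^n}e^{\eta|w|}\Nc(f_w)\le(1-\epsilon)^n\Nc(f)$. By \eqref{eq:action} and the boundedness of $m$, the last sum in the display tends to zero in $L^1(\mu)$ and at each point of $\Gamma o$. Therefore
\[
m_f=\nu_f*m_0+\rho_f\quad\text{and}\quad f\mu=\nu_f*\mu_0,
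\]
where $\nu_f=\sum_wt_w1_{\{wh_w\}}$ and $\rho_f=\sum_wm_{w\cdot b_w}$. Both have exponential moments.

Suppose that $t_w>0$. In Lemma \ref{lem:step}, $t\,(h\cdot f_0)\le f$ and $g\cdot f_g\le f$. Hence
\[
g_{i+1}\cdots g_nh_wY\subset\supp f_{(g_1,\dots,g_i)}\subset X_{g_i}
\]
for each $i$. So $wh_w$ is $\frac12$-Lipschitz on $Y$. The cocycle identity and Lemma \ref{lem:tight} bound the Lipschitz constant of $B(wh_w,\cdot)$ on $Y$ by a geometric series, uniformly in $w$.

Taking $f=1$ defines $\nu'$ and $\rho'$. Next let $S_0$ be the set of $g\in\Gamma_0$ with $(g^{-1}o,go)\in O^-\times O^+$. Its elements are uniformly tight on $Y$. After discarding finitely many, they are $\frac12$-Lipschitz on $Y$ and map $Y$ to within $3r_0/4$ of $y_0$. Choose $\nu_1>0$ on $S_0$, with an exponential moment, and so small that $f=f_0-\sum_{g\in S_0}\nu_1(g)\,g\cdot f_0$ is non-negative and Lipschitz. For this $f$, put $\nu=\nu_1+\nu_f$ and $\rho=\rho_f$. Then (1) and (4) hold, and $\nu$ has mass one because $\mu_0=\nu*\mu_0$.

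The inequality $\nu(g)m_0(\gamma)\le m_0(g\gamma)$ shows that each $g\in S$ maps $\{f_0>0\}\cap\Gamma o$ into itself. This set is dense in $Y$, so (2) holds. Summing another geometric series shows that $B(g,\cdot)$ is uniformly Lipschitz on $Y$ for $g\in S^*\cup\supp\nu'$. Each such $g$ is uniformly tight at one of two fixed distinct points of $Y$, by Lemma \ref{lem:tight}(3). This gives (3).
\end{proof}

\subsection{The cancellation step}
For $z\in\mfa_\theta^*\otimes\mathbb C$ with $\re z$ small, define
\[
\Lc_zf(y)=\sum_g\nu(g)e^{z(B(g,y))}f(gy).
\]
This is a holomorphic family of bounded operators on the space $\Lip(Y)$ of complex Lipschitz functions. For real $\xi$, Proposition \ref{prop:renewal} and Lemma \ref{lem:tight} give
\begin{equation}\label{eq:LY}
\norm{\Lc_{i\xi}f}_\infty\le\norm f_\infty,\qquad\Lip(\Lc^n_{i\xi}f)\le2^{-n}\Lip(f)+C\norm\xi\norm f_\infty.
\end{equation}

\begin{proposition}\label{prop:dolgopyat}
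There are $b_0,\eta,c,C>0$ such that if $\norm{\re z}\le\eta$ and $[\im z]\ge b_0$, then for all $n\ge0$ and $f\in\Lip(Y)$,
\[
\norm{\Lc_z^nf}_\infty\le C\norm z\,e^{-cn}\norm f_{\Lip}.
\]
\end{proposition}

All constants in this subsection are independent of $\xi$. We first introduce a pseudometric adapted to $\xi$ on the $S$-invariant set $Z=Y\cap\Lambda$.

An element $w\in S^n$ is $2^{-n}$-Lipschitz on $Y$, and its inverse is $e^{C|w|}$-Lipschitz. So, by Theorem \ref{thm:known}(2), there is $\lambda\in(0,1)$ with
\begin{equation}\label{eq:length}
|w|\ge cn\quad\text{and}\quad e^{-a(w)}\lesssim\lambda^n\qquad(w\in S^n).
\end{equation}
Put $d_\beta(y,y')=\norm{e_\beta(y)\wedge e_\beta(y')}$. For $w\in S^*$ and $y,y'\in Z$, Proposition \ref{prop:model}(2) gives
\begin{equation}\label{eq:dbeta}
d_\beta(wy,wy')\asymp\frac{\norm{\wedge^2\Psi_\beta(w)(e_\beta(y)\wedge e_\beta(y'))}}{\norm{\Psi_\beta(w)}^2}\le q_\beta(w)d_\beta(y,y').
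\end{equation}
Hence
\[
d_\xi(y,y'):=\sup_{n\ge0,\ w\in S^n}\lambda^{-n}\max_\beta|\xi_\beta|d_\beta(wy,wy')\asymp\max_\beta|\xi_\beta|d_\beta(y,y').
\]
Let $\sigma(w)$ be the $d_\xi$-diameter of $wZ$. By \eqref{eq:dense}, there is a finite set $Z_0\subset\Lambda\cap O^+$ such that $e_\beta(Z_0)$ spans $V'_\beta$ for every $\beta$. For $g\in S$ and $w\in S^*$ we have:
\begin{itemize}
\item[(a)] $g$ is $\min\{\lambda,Ce^{-a(g)}\}$-Lipschitz for $d_\xi$. Also $\sigma(gw)\le\lambda\sigma(w)$ and $\sigma(wg)\le\sigma(w)$.
\item[(b)] $\tau_\xi(w,\cdot)$ is $C_0$-Lipschitz for $d_\xi$, for a fixed $C_0>0$.
\item[(c)] $\sigma(w)\asymp\diam_{d_\xi}(wZ_0)\asymp\max_\beta|\xi_\beta|q_\beta(w)$, and $d_\xi(wy,wy')\lesssim\sigma(w)d(y,y')$.
\item[(d)] $\sigma(wg)\ge\lambda^{\ell(g)}\sigma(w)$, where $\ell(g)=C(1+|g|)$.
\end{itemize}
Here (a) follows from the definition and \eqref{eq:dbeta}, and (b) from Proposition \ref{prop:model}(2). Property (c) follows from \eqref{eq:dbeta}, because the wedges of vectors in $e_\beta(Z_0)$ span $\wedge^2V_\beta'$. Property (d) follows from (c), Proposition \ref{prop:model}(1) and
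\[
q_\beta(w)\le q_\beta(wg)\norm{\Psi_\beta(g)}^2\norm{\Psi_\beta(g^{-1})}^2.
\]

The next two lemmas provide oscillation of the phase on the sets $wZ$. From now on we suppress $\Psi_\beta$ when it acts on vectors. Let $e^+_\beta\in V_\beta'$ be a unit highest weight vector, and let $\mathsf N\subset\Hsf$ be the unipotent subgroup given by the positive roots.

\begin{lemma}\label{lem:lie}
Suppose $u_\beta\perp e_\beta^+$ for each $\beta\in\theta'$. If $\sum_\beta\langle e_\beta^+,nu_\beta\rangle$ is independent of $n\in\mathsf N$, then every $u_\beta$ is zero.
\end{lemma}

\begin{proof}
Let $\mathfrak n^-$ be the sum of the negative root spaces. Differentiating and transposing gives
\[
\sum_{\beta}\langle W_1\cdots W_je^+_{\beta},u_{\beta}\rangle=0
\]
for all $j\ge1$ and $W_1,\dots,W_j\in\mathfrak n^-$. The root space of $-\beta$ kills $e^+_{\beta'}$ whenever $\beta$ and $\beta'$ are distinct simple roots. So if $W_j$ lies in the root space of $-\beta$, then $u_\beta\perp W_1\cdots W_je_\beta^+$. These vectors and $e_\beta^+$ span $V_\beta'$. Indeed, $e_\beta^+$ generates $V'_\beta$ under $\mathfrak n^-$, and the negative simple root spaces generate $\mathfrak n^-$.
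\end{proof}

\begin{lemma}\label{lem:uni}
There are $c_1>0$ and a finite set $F\subset S^*$ with the following property. For each $\vartheta>0$ there is a finite set $T\subset S$, whose elements are $\vartheta$-Lipschitz for every $d_\xi$, such that for all $\xi$ and all $w\in S^*\smallsetminus F$ there are $g,g',v,v'\in T$ for which $\psi=\tau_\xi(g,\cdot)-\tau_\xi(g',\cdot)$ satisfies
\[
|\psi(y)-\psi(y')|\ge c_1\sigma(w)\qquad\text{for all }y\in wvZ,\ y'\in wv'Z.
\]
\end{lemma}

\begin{proof}
Choose $\gamma_n\in\Gamma_0$ with $(\gamma_n^{-1}o,\gamma_no)\to(x_0,y_0)$. By Proposition \ref{prop:model}(1) and the Cartan decomposition of $\Hsf$, we may assume that each $\Psi_\beta(\gamma_n)/\norm{\Psi_\beta(\gamma_n)}$ converges to the tensor product of a unit vector and $l'_\beta=\langle k_0e_\beta^+,\cdot\rangle$. Here $k_0$ lies in the maximal compact subgroup and does not depend on $\beta$.

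The set $\Gamma_1=\{\gamma\in\Gamma_0:\gamma^{-1}x_0\in O^-\}$ is Zariski dense by \eqref{eq:dense}. For $\gamma\in\Gamma_1$, Proposition \ref{prop:renewal}(4) gives $\gamma_n\gamma\in S$ for large $n$. Then Proposition \ref{prop:model}(2) shows that $l'_\beta(\gamma e_\beta(y))\neq0$ for $y\in Z$. For $y\in Z$ and $u=(u_\beta)$ with $u_\beta\perp e_\beta(y)$, put
\[
L_\gamma(y,u)=\sum_\beta\frac{l'_\beta(\gamma u_\beta)}{l'_\beta(\gamma e_\beta(y))}.
\]
We regard the signs of the vectors $e_\beta(y)$ as part of the data.

Suppose that $L_\gamma(y,u)$ is constant in $\gamma\in\Gamma_1$. Clearing denominators and using Zariski density, we see that it is constant on the part of $\Hsf$ where it is defined. Write $e_\beta(y)=\pm k_1e^+_\beta$ for all $\beta$, with $k_1$ in the maximal compact subgroup. On $k_0\mathsf Nk_1^{-1}$ the denominators are constant and equal to $\pm1$, so Lemma \ref{lem:lie} gives $u=0$. By compactness and homogeneity, there are therefore a finite set $\Gamma_2\subset\Gamma_1$ and $c_2>0$ with
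\begin{equation}\label{eq:L}
\max_{\gamma,\gamma'\in\Gamma_2}|L_\gamma(y,u)-L_{\gamma'}(y,u)|\ge c_2\max_\beta\norm{u_\beta}\qquad\text{for all }y,u.
\end{equation}

For nearby $y,y'\in Z$, the vector $e_\beta(y')$ is proportional to $e_\beta(y)+u_\beta$, where $u_\beta\perp e_\beta(y)$ and $\norm{u_\beta}\asymp d_\beta(y,y')$. For $\gamma\in\Gamma_2$, the functions
\[
e\mapsto\log\norm{\gamma_n\gamma e}-\log\norm{\Psi_\beta(\gamma_n)}
\]
converge in $C^1$ to $\log|l'_\beta(\gamma e)|$ on a neighborhood of $\pm e_\beta(Z)$. So there are $r_2>0$ and $n_0$ such that, if $d(y,y')\le r_2$ and $n\ge n_0$, the function $\psi$ attached to $g=\gamma_n\gamma$ and $g'=\gamma_n\gamma'$ satisfies
\[
\big|\psi(y')-\psi(y)-(L_\gamma-L_{\gamma'})\big(y,(\xi_\beta u_\beta)_\beta\big)\big|\le\frac{c_2}2\max_\beta|\xi_\beta|\norm{u_\beta}
\]
for all $\gamma,\gamma'\in\Gamma_2$. (The terms $\log\norm{e_\beta(y)+u_\beta}$ cancel between $g$ and $g'$.) By \eqref{eq:L}, some choice of $\gamma,\gamma'$ gives $|\psi(y')-\psi(y)|\gtrsim d_\xi(y,y')$, uniformly in $n\ge n_0$.

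Let $F=\{w\in S^*:\diam_d(wZ)>r_2\}$, which is finite by Lemma \ref{lem:tight}(1). For $w\notin F$, property (c) now provides $z,z'\in Z_0$ and $g,g'\in\gamma_n\Gamma_2$ with
\[
|\psi(wz)-\psi(wz')|\ge2c_1\sigma(w),
\]
where $c_1>0$ is independent of $w$ and $n$. By (b) and (c), $\psi\circ w$ is $C\sigma(w)$-Lipschitz for $d$. By \eqref{eq:pairs} and Proposition \ref{prop:renewal}(4), for each $z\in Z_0$ there is $v_z\in S$, with $a(v_z)$ as large as we like, which maps $Z$ to within $c_1/(2C)$ of $z$. Take $T=\gamma_n\Gamma_2\cup\{v_z:z\in Z_0\}$ with $n$ large. Its elements are $\vartheta$-Lipschitz by (a).
\end{proof}

For functions on $Z$, let $\Qc f(y)=\sum_g\nu(g)e^{i\tau_\xi(g,y)}f(gy)$. Put $A=2C_0/(1-\lambda)$ and $\epsilon_0=1/(2C_0)$. For a $d_\xi$-Lipschitz function $f$ and $w\in S^*$, define
\[
\norm f_w=\max\Big\{\sup_{wZ}|f|,\ A^{-1}\Lip_{d_\xi}(f|_{wZ})\Big\}.
\]
Clearly $\norm f_{ww'}\le\norm f_w$. By (a) and (b),
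\begin{equation}\label{eq:lipgain}
A^{-1}\Lip_{d_\xi}(\Qc f|_{wZ})\le\frac{1+\lambda}2\sum_g\nu(g)\norm f_{gw}.
\end{equation}
Together with the triangle and Cauchy--Schwarz inequalities, this gives
\begin{equation}\label{eq:nogain}
\norm{\Qc f}_w^2\le\sum_g\nu(g)\norm f_{gw}^2.
\end{equation}
Fix $T$ from Lemma \ref{lem:uni} with $\vartheta=c_1/(100A)$.

\begin{lemma}\label{lem:gain}
For each $t\in(0,\epsilon_0)$ there is $\epsilon\in(0,1)$ such that the following holds. If $w\in S^*\smallsetminus F$, $t<\sigma(w)\le\epsilon_0$, and $f$ is $d_\xi$-Lipschitz, then some $v\in T$ satisfies
\[
\norm{\Qc f}^2_{wv}\le(1-\epsilon)\sum_h\nu(h)\norm f_{hw}^2.
\]
\end{lemma}

\begin{proof}
Write $n_h=\norm f_{hw}$. It suffices to find $v,h_0\in T$ with
\begin{equation}\label{eq:goal}
\sup_{wvZ}|\Qc f|\le\sum_h\nu(h)n_h-\epsilon'\nu(h_0)n_{h_0},
\end{equation}
where $\epsilon'\in(0,1)$ depends only on $t$. Indeed, by Cauchy--Schwarz the square of the right side is at most $(1-\epsilon'\nu(h_0))\sum_h\nu(h)n_h^2$, and \eqref{eq:lipgain} handles the Lipschitz part of the norm.

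Take $g,g',v,v',\psi$ from Lemma \ref{lem:uni}. For $y\in wvZ$ and $y'\in wv'Z$,
\[
c_1\sigma(w)\le|\psi(y)-\psi(y')|\le2C_0\sigma(w)\le1.
\]
For $h\in\{g,g'\}$, the function $f\circ h$ varies on $wZ$ by at most $c_1\sigma(w)n_h/100$. If $|f\circ h|\le n_h/2$ somewhere on $wZ$, then $|f\circ h|\le3n_h/4$ on all of $wZ$, and \eqref{eq:goal} holds.

Otherwise, the arguments of $f\circ g$ and $f\circ g'$ each vary by at most $c_1\sigma(w)/25$ on $wZ$. Let $\Theta(y)\in\Rb/2\pi\mathbb Z$ be the difference of the arguments of the $g$-term and the $g'$-term in $\Qc f(y)$. Then $\Theta(y)$ and $\Theta(y')$ are at least $c_1t/2$ apart whenever $y\in wvZ$ and $y'\in wv'Z$. So on one of these sets, say $wvZ$, the angle $\Theta$ stays at least $c_1t/4$ from zero. Complex numbers $z,z'$ at angle $\Theta$ satisfy
\[
|z+z'|\le|z|+|z'|-\tfrac12(1-\cos\Theta)\min\{|z|,|z'|\}.
\]
The two terms have moduli at least $\nu(g)n_g/2$ and $\nu(g')n_{g'}/2$. So \eqref{eq:goal} holds with $h_0\in\{g,g'\}$ chosen to minimize $\nu(h_0)n_{h_0}$.
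\end{proof}

It remains to show that this gain occurs often, although a long excursion into a cusp can jump over the range $t<\sigma(w)\le\epsilon_0$.

\begin{proof}[Proof of Proposition \ref{prop:dolgopyat}]
\emph{Step 1: decay for $\Qc$.} Choose an integer $N\geq1$ with
\[
\sum_{\ell(g)>N}\nu(g)\ell(g)<\tfrac14,
\]
put $t=\lambda^N\epsilon_0$, and take $\epsilon$ from Lemma \ref{lem:gain}. By (c), we may assume that $[\xi]\geq2$ is so large that $\sigma>\epsilon_0$ on $F\cup\{\id\}$. Fix $f$ with $\norm f_{\id}\le1$.

Let $g_1,g_2,\ldots$ be independent with law $\nu$, and put $w_{k,j}=g_{k+1}\cdots g_j$. For $k=0,N,2N,\ldots$, define the stopping times
\[
i_k=\min\{j>k:\sigma(w_{k,j})\le\epsilon_0\},\qquad j_k=\min\{j>k:\sigma(w_{k,j})\le t\}.
\]
By (a) and (c), there is an integer $L\lesssim\log[\xi]$ with
\[
i_k\le j_k\le i_{k+N}\qquad\text{and}\qquad j_k\le k+L.
\]
Call $k\ge N$ \emph{good} if $i_k<j_k$, and \emph{bad} otherwise. For good $k$, Lemma \ref{lem:gain} applies to $\Qc^{k-1}f$ and $w_{k,i_k}$. It gives $v_k\in T$, which we choose as a function of $k$ and $w_{k,i_k}$. Let $I_k=1-\epsilon$ if $k$ is good and $g_{i_k+1}=v_k$, and let $I_k=1$ otherwise.

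Put $H_k=\norm{\Qc^kf}^2_{w_{k,j_k}}$. Both $H_k$ and $I_k$ are functions of $(g_j)_{j>k}$. Apply Lemma \ref{lem:gain} if $I_k\ne1$, or \eqref{eq:nogain} if $I_k=1$. Then apply \eqref{eq:nogain} another $N-1$ times. Since $j_{k-N}\le i_k$, we get
\[
H_k\le I_k\,\Eb\big[\norm{\Qc^{k-N}f}^2_{w_{k-N,i_k}}\,\big|\,(g_j)_{j>k}\big]\le I_k\,\Eb\big[H_{k-N}\,\big|\,(g_j)_{j>k}\big].
\]
Let $n\ge L$ be a multiple of $N$. From now on $k$ ranges over $N,2N,\dots,n$. Iterating, and using $H_0\le1$ and $j_n\le2n$, we obtain for each $y\in Z$
\begin{equation}\label{eq:prod}
|\Qc^{2n}f(y)|^2\le\Eb|\Qc^nf(w_{n,2n}y)|^2\le\Eb H_n\le\Eb\prod_kI_k.
\end{equation}

Now reveal the letters in increasing order. The letters up to time $i_k$ determine all earlier $I_{k'}$, whether $k$ is good, and $v_k$. The next letter is independent of them and has law $\nu$. So, with $p=\min_T\nu$, the conditional expectation of $I_k$ is at most $1-\epsilon p$ when $k$ is good. Hence $\Eb[(1-\epsilon p)^{-\#\{\text{good }k\}}\prod_kI_k]\le1$, and
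\begin{equation}\label{eq:split}
\Eb\prod_kI_k\le(1-\epsilon p)^{n/(2N)}+\mathbb P\Big(\#\{\text{bad }k\}>\frac n{2N}\Big).
\end{equation}

Suppose that $k_1<\dots<k_q$ are bad and share the value $i_k=j_k=j$. By (a),
\[
\epsilon_0<\sigma(w_{k_1,j-1})\le\lambda^{(q-1)N}\sigma(w_{k_q,j-1}),\qquad\text{while}\qquad\sigma(w_{k_q,j})\le\lambda^N\epsilon_0.
\]
So (d) forces $\ell(g_j)>qN$. It follows that
\[
N\cdot\#\{\text{bad }k\}\le\sum_{j\le2n}\ell(g_j)1_{\{\ell(g_j)>N\}}.
\]
The summands are independent and identically distributed, with mean less than $\frac14$ and with an exponential moment. By Chernoff's bound, the probability in \eqref{eq:split} is at most $e^{-cn}$. Since $\Qc$ does not increase the supremum norm, \eqref{eq:prod} gives
\begin{equation}\label{eq:Q}
\norm{\Qc^nf}_\infty\lesssim e^{-cn}\norm f_{\id}\qquad\text{for all }n\ge C\log[\xi].
\end{equation}

\emph{Step 2: decay for $\Lc_{i\xi}$.} Let $f\in\Lip(Y)$ have norm one, and put $\tilde f=e^{iu_\xi}f|_Z$. By Proposition \ref{prop:model}(3), $|\Lc_{i\xi}^{2n}f|=|\Qc^{2n}\tilde f|$ on $Z$. The function
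\[
f'(y)=\sum_w\nu^{*n}(w)e^{i\tau_\xi(w,y)}\tilde f(wy_0)
\]
satisfies $\norm{f'}_{\id}\le1$ by (b), and $\norm{\Qc^n\tilde f-f'}_\infty\lesssim2^{-n}\norm\xi$. For $n\ge C\log[\xi]$, \eqref{eq:Q} therefore gives $\sup_Z|\Lc^{2n}_{i\xi}f|\lesssim\norm\xi e^{-cn}$. If $w\in S^n$, then $wY$ lies within $2^{-n}$ of $Z$. So by \eqref{eq:LY},
\[
\norm{\Lc_{i\xi}^{3n}f}_\infty\le\sup_Z|\Lc_{i\xi}^{2n}f|+2^{-n}\Lip(\Lc_{i\xi}^{2n}f)\lesssim\norm\xi e^{-cn}.
\]
For $n\le C\log[\xi]$, this bound is trivial once $c$ is small. Using \eqref{eq:LY} to pass to all powers, we obtain the proposition for $\re z=0$.

\emph{Step 3: small real parts.} Fix a small $\eta'>0$, and let $\zeta$ be real with $\norm\zeta=\eta'$. For $y\in Y$, consider the holomorphic function $s\mapsto\Lc^n_{i\xi+s\zeta}f(y)$ on the half-disc $\{|s|\le1,\ \re s\ge0\}$. It is bounded by $C^n$ everywhere, by the exponential moment. If $[\xi]$ is large, Step 2 bounds it by $C\norm\xi e^{-cn}$ on the diameter. Let $\omega(s)$ be the harmonic measure of the semicircle seen from $s$. By subharmonicity of the logarithm of the modulus,
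\[
|\Lc^n_{i\xi+s\zeta}f(y)|\lesssim\norm\xi\, e^{-cn(1-\omega(s))}C^{n\omega(s)}.
\]
Since $\omega(s)\to0$ as $s\downarrow0$, the right side is at most $\norm\xi e^{-cn/2}$ for $s$ in a fixed interval $[0,s_0]$. Take $\eta=s_0\eta'$.
\end{proof}

\subsection{Continuing the Poincar\'e series}
For real functions $\varphi_1,\varphi_2$ on $X$ with $\norm{\varphi_i}_{\Lip}\le1$, set
\[
\Pc(z)=\sum_{\gamma\in\Gamma}m(\gamma)e^{z(\kappa_\theta(\gamma))}\varphi_1(\gamma^{-1}o)\varphi_2(\gamma o).
\]

\begin{proposition}\label{prop:series}
There are $\eta_1\in(0,\delta)$, $\eta_2,c_*>0$, and a holomorphic function $\mathsf s$ on $\{\zeta\in\mfa_\theta^*\otimes\mathbb C:\norm\zeta<\eta_2\}$, real for real $\zeta$, with $\mathsf s(0)=0$ and $|\mathsf s|<\eta_1/2$, such that the following hold uniformly in $\varphi_1,\varphi_2$.
\begin{enumerate}
\item For $\norm\zeta<\eta_2$, the function $s\mapsto\Pc(\zeta-s\phi)$ continues holomorphically to $\re s\ge-\eta_1$, apart from at most a simple pole at $\mathsf s(\zeta)$. It is $O(|s|^2)$ for $|\re s|\le\eta_1\le|s|$. The residue $\mathsf r(\zeta)$ is holomorphic in $\zeta$, and $\mathsf r(0)=c_*\bar\mu(\varphi_1)\mu(\varphi_2)$.
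\item For every real $\zeta$, the function $s\mapsto\Pc(i\zeta-s\phi)$ continues holomorphically from $\re s>0$ to the region where $|\re s|\le\eta_1$ and $[\zeta-(\im s)\phi]>b_0$. It is $O(\norm\zeta^2+|s|^2)$ there.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\tilde m$ and $\tilde m_0$ be the products of $m$ and $m_0$ with $\gamma\mapsto\varphi_1(\gamma^{-1}o)$. Put
\[
\tilde\rho=\tilde m_0-\nu*\tilde m_0,\qquad\tilde\rho'=\tilde m-\nu'*\tilde m_0.
\]
By Proposition \ref{prop:renewal} and Lemma \ref{lem:tight}(2), $|\tilde\rho|\le\rho+C\nu*(e^{-a}m_0)$, and similarly for $\tilde\rho'$. So both have uniformly bounded exponential moments, by \eqref{eq:sums}. Also $\tilde\rho(\gamma)=0$ unless $\gamma o\in Y$.

For $\re z$ small, define $F_z(y)=\sum_g\nu'(g)e^{z(B(g,y))}\varphi_2(gy)$ on $Y$. Then $\norm{F_z}_{\Lip}\lesssim1+\norm z$. Suppose that $\sum_\gamma m(\gamma)e^{\re z(\kappa_\theta(\gamma))}<\infty$ and that $f_z\in C(Y)$ solves $(1-\Lc_z)f_z=F_z$. Using $\kappa_\theta(g\gamma)=B(g,\gamma o)+\kappa_\theta(\gamma)$, we get
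\begin{equation}\label{eq:formula}
\begin{split}
\Pc(z)&=\sum_\gamma e^{z(\kappa_\theta(\gamma))}\big(\tilde\rho'(\gamma)\varphi_2(\gamma o)+\tilde m_0(\gamma)F_z(\gamma o)\big)\\
&=\sum_\gamma e^{z(\kappa_\theta(\gamma))}\big(\tilde\rho'(\gamma)\varphi_2(\gamma o)+\tilde\rho(\gamma)f_z(\gamma o)\big).
\end{split}
\end{equation}
If $\eta_2$ is small relative to $\eta_1$, the convergence assumption holds for $z=\zeta-s\phi$ with $\norm\zeta<\eta_2$ and $\re s\ge\eta_1/2$. The last sum converges whenever $\re z$ is small. So it is enough to continue $f_z$, which we do in three ranges.

\emph{Large frequencies.} If $[\im z]\ge b_0$, then by Proposition \ref{prop:dolgopyat} the series $f_z=\sum_n\Lc_z^nF_z$ converges locally uniformly, and $\norm{f_z}_\infty\lesssim\norm z^2$. This proves (2). Since $[\phi]>0$, it also proves (1) for large $|\im s|$.

\emph{Intermediate frequencies.} We claim that $\Lc_{i\xi}$ has spectral radius less than $1$ on $\Lip(Y)$ when $[\xi]>0$. By \eqref{eq:LY}, its spectral radius is at most $1$. By \eqref{eq:LY}, compactness of $\Lip(Y)\to C(Y)$ and Hennion's theorem \cite{Hen}, its essential spectral radius is at most $\frac12$. If the claim fails, there is thus an eigenfunction $f$ with an eigenvalue of modulus one. Normalize it so that $\max|f|=|f(y)|=1$. Then all the numbers $e^{i\xi(B(w,y))}f(wy)$, $w\in S^n$, are equal and have modulus one. So $|\Lc^n_{iq\xi}(f^q)(y)|=1$ for all positive integers $n$ and $q$. For large $q$ this contradicts Proposition \ref{prop:dolgopyat}. Hence the series for $f_z$ also converges uniformly near any compact subset of $i\Rb\phi\smallsetminus\{0\}$.

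\emph{Small frequencies.} Since $\mu_0$ is stationary, \eqref{eq:LY} shows that $\Lc_0^nf\to\mu_0(f)$ exponentially fast in $\Lip(Y)$. By analytic perturbation theory, for $z$ near $0$ the operator $\Lc_z$ has a simple eigenvalue $\mathsf e(z)$ with eigenprojection $\Pi_z$. Both are holomorphic, $\mathsf e(0)=1$, $\Pi_0f=\mu_0(f)$, and
\[
(1-\Lc_z)^{-1}-\frac{\Pi_z}{1-\mathsf e(z)}
\]
is holomorphic. The derivative of $1-\mathsf e(-s\phi)$ at $s=0$ is
\[
\ell_\phi=\iint\phi(B(g,y))\,d\nu(g)\,d\mu_0(y)=\frac1n\iint\phi(B(w,y))\,d\nu^{*n}(w)\,d\mu_0(y).
\]
Letting $n\to\infty$ and using tightness, \eqref{eq:length} and Theorem \ref{thm:known}(1), we see that $\ell_\phi>0$. By the implicit function theorem, $\mathsf e(\zeta-s\phi)=1$ has a unique solution $s=\mathsf s(\zeta)$ near $0$, and this zero is simple. It is real for real $\zeta$, by uniqueness.

For small $\eta_1$ and then small $\eta_2$, the three ranges cover the strip $|\re s|\le\eta_1$, and the definitions of $f_z$ agree on their overlaps. This proves (1), except for the value of $\mathsf r(0)$. Since $\mu_0(F_0)=(\nu'*\mu_0)(\varphi_2)=\mu(\varphi_2)$, formula \eqref{eq:formula} gives
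\[
\mathsf r(0)=\ell_\phi^{-1}\tilde\rho(\Gamma)\mu(\varphi_2),
\]
and $\tilde\rho$ does not depend on $\varphi_2$. Substituting $\gamma^{-1}$ for $\gamma$ in $\Pc(-s\phi)$ exchanges $\phi$ with $\bar\phi$ and $\varphi_1$ with $\varphi_2$. The same formula for $\bar\phi$ then shows that $\mathsf r(0)=c_*\bar\mu(\varphi_1)\mu(\varphi_2)$, with $c_*=\rho(\Gamma)/\ell_\phi$. Finally, if $\rho=0$, then $m_0=\nu^{*n}*m_0$ for all $n$. Every orbit point where $f_0>0$ would then lie within $2^{-n}$ of $\Lambda$ for all $n$, which is absurd. So $c_*>0$.
\end{proof}

\subsection{Finishing the proof}\label{sec:finish}
Fix a smooth probability density $\omega$ supported in $(0,1)$. For $t\in(0,1)$, let $h_\pm(x)=\int1_{[0,\infty)}(x\pm ty)\omega(y)\,dy$. Then $h_-\le1_{[0,\infty)}\le h_+$, and
\[
\hat h_\pm(s):=\int h_\pm(x)e^{-(\delta+s)x}dx=\frac1{\delta+s}\int e^{\pm t(\delta+s)y}\omega(y)\,dy.
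\]
For $|s|\le\eta_1$ this equals $(\delta+s)^{-1}+O(t)$. For $|\re s|\le\eta_1$ and $n\ge0$, integration by parts gives
\begin{equation}\label{eq:hhat}
\hat h_\pm(s)=O_n\big(t^{-n}(1+|s|)^{-n-1}\big).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:equi}]
Let $\varphi_1,\varphi_2\ge0$ be as above. By Laplace inversion,
\begin{multline*}
\sum_\gamma\varphi_1(\gamma^{-1}o)\varphi_2(\gamma o)\,h_\pm\big(R-\phi(\kappa_\theta(\gamma))\big)\\
=\frac1{2\pi i}\int_{\re s=\eta_1}\hat h_\pm(s)e^{(\delta+s)R}\Pc(-s\phi)\,ds.
\end{multline*}
Move the line to $\re s=-\eta_1$, using Proposition \ref{prop:series}(1) and \eqref{eq:hhat} with $n=3$. The result is
\[
\delta^{-1}\mathsf r(0)e^{\delta R}+O\big(te^{\delta R}+t^{-3}e^{(\delta-\eta_1)R}\big).
\]
Take $t=e^{-\eta_1R/4}$ and $C_\phi=c_*/\delta$. Since $h_-\le 1_{[0,\infty)}\le h_+$, we obtain
\begin{equation}\label{eq:products}
\sum_{\phi(\kappa_\theta(\gamma))\le R}\varphi_1(\gamma^{-1}o)\varphi_2(\gamma o)=C_\phi\bar\mu(\varphi_1)\mu(\varphi_2)e^{\delta R}+O\big(e^{(\delta-\eta_1/4)R}\big).
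\end{equation}

Now let $\norm f_{\Lip}\le1$, and extend $f$ to $M^2$ with bounded Lipschitz norm. By \eqref{eq:U}, replacing $U_\theta(\gamma^{\pm1})$ by $\gamma^{\pm1}o$ changes each term of the sum in the theorem by $O(e^{-a(\gamma)})$. By \eqref{eq:sums}, the total change is $O(e^{(\delta-c)R})$.

The space $M$ is a compact subset of a manifold, say of dimension $n$. So for each small $r>0$ it has a partition of unity consisting of $O(r^{-n})$ functions, with Lipschitz norms $O(r^{-1})$ and supports of diameter at most $r$. Approximate $f$ to within $O(r)$ by a linear combination, with bounded coefficients, of products of two such functions. Applying \eqref{eq:products} to each product gives the required main term, with error
\[
O\big(re^{\delta R}+r^{-2n-2}e^{(\delta-\eta_1/4)R}\big).
\]
Taking $r=e^{-\eta_1R/(8n+12)}$ completes the proof.
\end{proof}

\section{The proof of Theorem \ref{thm:ball}}

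In this section $\norm\cdot$ is the given Euclidean norm, which we use to identify $\mfa_\theta$ with its dual. We take $\varphi_1=\varphi_2=1$ in Proposition \ref{prop:series}. We first choose $\phi$, and then reduce the count to an integral to which stationary phase applies.

\subsection{Choosing the functional}

\begin{lemma}\label{lem:min}
There is a unit functional $\phi$ with $\delta=\delta^\phi_\Gamma<\infty$ whose function $\mathsf s$ satisfies $d\mathsf s(0)=0$ on $\phi^\perp$.
\end{lemma}

\begin{proof}
By Theorem \ref{thm:known}(1), $\sum_{\alpha\in\theta}\omega_\alpha$ has finite critical exponent. So the infimum $\delta$ of $\delta^\psi_\Gamma$ over unit functionals $\psi$ is finite. Take a minimizing sequence $\psi_n\to\phi$ whose Patterson--Sullivan measures converge weakly to a measure $\mu'$. Then $d\gamma_*\mu'/d\mu'=e^{-\delta\phi(B(\gamma^{-1},\cdot))}$, and $\mu'$ has full support in $\Lambda$.

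Suppose that $\phi(\kappa_\theta(\gamma_n))$ is bounded above for some distinct $\gamma_n$. We may assume that $\gamma_n^{\pm1}o\to x^\pm$ and $\gamma_n^{-1}x^+\to x'$. Choose a non-empty open set $O\subset\Lambda$ whose closure avoids $x^-$ and $x'$. The compact sets $\gamma_n\overline O$ converge to $x^+$, and do not contain it for large $n$. So infinitely many of them are pairwise disjoint. But by Lemma \ref{lem:tight}(3),
\[
\mu'(\gamma_nO)=\int_Oe^{-\delta\phi(B(\gamma_n,x))}d\mu'(x)\gtrsim1,
\]
a contradiction. Theorem \ref{thm:known}(1) now shows that $\phi(\kappa_\theta(\gamma))\ge c|\gamma|-C$. It follows that $\delta_\Gamma^{\psi_n}\to\delta^\phi_\Gamma$, so $\delta^\phi_\Gamma=\delta$.

Let $\zeta\perp\phi$ be real and small. By Landau's theorem, a Dirichlet series with positive coefficients is singular at its abscissa of convergence. So $\Pc(\zeta-s\phi)$ converges for $s>\mathsf s(\zeta)$. For these $s$, the functional $(\delta+s)\phi-\zeta$ has critical exponent at most $1$, and hence norm at least $\delta$. Thus $(\delta+\mathsf s(\zeta))^2+\norm\zeta^2\ge\delta^2$, with equality at $\zeta=0$. Differentiating at $0$ proves the lemma.
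\end{proof}

\subsection{Finishing the proof}
We use the following form of stationary phase \cite[Thm.\ 7.7.5]{Hor}. Let $u\in C_c^\infty(\Rb^{2k})$, and let $\Theta$ be a smooth complex function near $\supp u$ with $\re\Theta\le\Theta(0)\in\Rb$. Suppose that $0$ is its only critical point and is non-degenerate. Then
\[
(R/2\pi)^ke^{-R\Theta(0)}\int ue^{R\Theta}
\]
has a complete asymptotic expansion in powers of $R^{-1}$. Its constant term is $u(0)\det(-\Theta''(0))^{-1/2}$, for a suitable square root.

\begin{proof}[Proof of Theorem \ref{thm:ball}]
Take $\phi$ from Lemma \ref{lem:min}, and put $W=\phi^\perp$ and $k=\dim W$. If $k=0$, Theorem \ref{thm:count} applies, so assume $k\ge1$. Let $p(\gamma)$ be the orthogonal projection of $\kappa_\theta(\gamma)$ to $W$, and put $T(q)=\sqrt{1-\norm q^2}$.

For small $\zeta\in W$ we have $\mathsf r(i\zeta)\ne0$, while $\Pc(i\zeta-s\phi)$ converges for $\re s>0$. Hence $\re\mathsf s(i\zeta)\le0$, and the Hessian $\Sigma$ of $\mathsf s|_W$ at $0$ is positive semidefinite. Near the origin of $W\times W$, define
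\[
\Theta(q,\zeta)=(\delta+\mathsf s(i\zeta))T(q)-i\langle\zeta,q\rangle.
\]
Then $\re\Theta\le\delta=\Theta(0)$. The origin is a critical point, by Lemma \ref{lem:min}, and
\[
\det(-\Theta''(0))=\det\begin{pmatrix}\delta I&iI\\ iI&\Sigma\end{pmatrix}=\det(I+\delta\Sigma)>0.
\]
So it is an isolated critical point.

Choose smooth cutoffs $\chi_1,\chi_2\colon W\to[0,1]$, equal to $1$ near $0$, such that these properties hold and there is no other critical point near the support of $\chi_1(\zeta)\chi_2(q)$. On $\supp(1-\chi_1)$, the norm $\norm\zeta$ is bounded below. Since $[\phi]>0$, there are $C_1,C_2$ such that for all these $\zeta$ and for $|\re s|\le\eta_1$:
\begin{itemize}
\item if $|\im s|\ge C_1\norm\zeta$, then $[\zeta-(\im s)\phi]>b_0$;
\item if $|\im s|\le C_1\norm\zeta$, then $|\delta+s|\le C_2\norm\zeta$.
\end{itemize}
Shrink the support of $\chi_2$ so that $\norm{\nabla T}\le1/(2C_2)$ on it.

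If $\norm{\kappa_\theta(\gamma)}\le R$ and $\chi_2(p(\gamma)/R)\ne1$, then $\phi(\kappa_\theta(\gamma))\le(1-c)R$. Also, $\phi(\kappa_\theta(\gamma))<0$ for only finitely many $\gamma$. So by Theorem \ref{thm:count}, up to an error $O(e^{(1-c)\delta R})$, the number we seek lies between the two sums
\[
N_\pm(R)=\sum_\gamma\chi_2\Big(\frac{p(\gamma)}R\Big)\,h_\pm\Big(R\,T\Big(\frac{p(\gamma)}R\Big)-\phi(\kappa_\theta(\gamma))\Big).
\]
Here we take $t=e^{-\eta_1R/(k+4)}$ in the definition of $h_\pm$. Laplace inversion, followed by Fourier inversion on $W$, gives
\[
N_\pm(R)=\int_W\frac1{2\pi i}\int_{\re s=1/R}\hat h_\pm(s)J(s,\zeta)\Pc(i\zeta-s\phi)\,ds\,d\zeta,
\]
where
\[
J(s,\zeta)=\Big(\frac R{2\pi}\Big)^k\int_W\chi_2(q)e^{R((\delta+s)T(q)-i\langle\zeta,q\rangle)}dq.
\]
The integrals converge absolutely, since $\norm{J(s,\cdot)}_{L^1}$ grows polynomially in $|s|$ and $\hat h_\pm$ decays rapidly. For $|\re s|\le\eta_1$ we have $|J(s,\zeta)|\lesssim R^ke^{(\delta+\re s)R}$. We split the $\zeta$-integral using $\chi_1$ and $1-\chi_1$.

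\emph{The part with $1-\chi_1$.} Using Proposition \ref{prop:series}(2), move the two half-lines $|\im s|\ge C_1\norm\zeta$ to $\re s=-\eta_1$. By \eqref{eq:hhat} with $n=k+3$, their total contribution, after integration in $\zeta$, is
\begin{equation}\label{eq:err}
O\big(t^{-k-3}R^ke^{(\delta-\eta_1)R}\big)=O\big(tR^ke^{\delta R}\big).
\end{equation}
The rest of the contour consists of a vertical segment and two horizontal ones, of total length $O(\norm\zeta)$. On the vertical segment, $|\Pc(i\zeta-s\phi)|\le\Pc(-\phi/R)\lesssim R$. On the horizontal ones, it is $O(\norm\zeta^2)$. On all three, the functions
\[
q\mapsto\norm\zeta^{-1}\big((\delta+s)T(q)-i\langle\zeta,q\rangle\big)
\]
have uniformly bounded derivatives of each order on $\supp\chi_2$, and gradient of norm at least $\frac12$. Repeated integration by parts gives
\[
J(s,\zeta)=O_n\big(R^ke^{\delta R}(R\norm\zeta)^{-n}\big)
\]
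for all $n$. So this part of $N_\pm(R)$ is $O_n(R^{-n}e^{\delta R})$ for all $n$.

\emph{The part with $\chi_1$.} Using Proposition \ref{prop:series}(1), move the whole line to $\re s=-\eta_1$. We pick up the residue $\hat h_\pm(\mathsf s(i\zeta))J(\mathsf s(i\zeta),\zeta)\mathsf r(i\zeta)$. The new line contributes at most \eqref{eq:err}. So does replacing $\hat h_\pm(\mathsf s(i\zeta))$ by $(\delta+\mathsf s(i\zeta))^{-1}$.

Altogether, for both signs and every $n$,
\[
N_\pm(R)=\Big(\frac R{2\pi}\Big)^k\iint\frac{\chi_1(\zeta)\chi_2(q)\,\mathsf r(i\zeta)}{\delta+\mathsf s(i\zeta)}\,e^{R\Theta(q,\zeta)}\,dq\,d\zeta+O_n\big(R^{-n}e^{\delta R}\big).
\]
Stationary phase now gives the expansion. Since the counting function is real and non-negative, the coefficients are real, and
\[
c_0=C_\phi\det(I+\delta\Sigma)^{-1/2}>0.
\]
The last assertion of the theorem is the case $\theta=\Delta$, with $\mathsf K$ chosen to be the stabilizer of $x$.
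\end{proof}

\end{document}
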